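\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,mdframed}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\fro}[1]{\lVert #1\rVert_F}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Cross}{\mathsf{Cross}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator*{\median}{median}

\title{Two-Party Linear Programming with Subcubic Communication}
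\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two sites each hold some of the constraints of a linear program with $d$ variables and $L$-bit integer coefficients, and they wish to solve it exactly. The best known protocols communicate $\Ot(d^3L)$ bits. We give a randomized protocol that communicates $\Ot(d^{5/2}L^{3/2})$ bits, for any number of constraints and with no assumption on conditioning. For coefficients of polylogarithmic length, this lowers the exponent of $d$ from $3$ to $5/2$. The protocol takes $\Ot(dL)$ rounds, which we show is optimal up to polylogarithmic factors among all protocols with polynomial communication. As consequences we obtain subcubic protocols for linear separability, Chebyshev regression and exact least absolute error regression.
\end{abstract}

\section{Introduction}

Many learning tasks are linear programs with one variable per feature and one constraint per data item. When the items are stored at different sites, the main cost of such a task is often the communication between them. Assadi, Karpov and Zhang~\cite{AKZ19} showed that this cost can be made almost independent of the number of constraints, and they nearly determined its tradeoff with the number of rounds in every fixed dimension. The dependence on the dimension has remained open, even for two sites.

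The best general bound is cubic in the dimension. It comes from cutting planes: an optimal vertex takes about $d^2L$ bits to write down, each cut reveals about one of them, and a cut costs about $d$ bits to send. In this paper we show that two sites can do polynomially better.

\paragraph{Problem Definition.} An instance consists of an objective $c\in\mathbb Z^d$ and $n$ constraints $a\cdot x\ge b$ on $x\in\IR^d$. All coefficients are integers of absolute value at most $2^L$. To \emph{solve} the instance is to output an exact minimizer of $c\cdot x$, or to report correctly that the program is infeasible or unbounded. There is no restriction on $n$, which may be as large as $2^{\Theta(dL)}$. The notation $\Ot(\cdot)$ hides factors polylogarithmic in $dL$, and no factor depending on $n$.

\paragraph{Computational Model.} We use the two-party model of Yao~\cite{Yao79}. The constraints are divided arbitrarily between Alice and Bob, both know $c$, and both must output the answer. A \emph{round} is one message. We count rounds and bits, and local computation is free. Up to constant factors, this is the coordinator model of~\cite{AKZ19} with two sites.

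\subsection{Our Contributions and Related Work}

\begin{mdframed}
\begin{result}\label{res:upper}
Two parties can solve a linear program exactly, with probability $1-O(1/(dL))$, using $\Ot(d^{5/2}L^{3/2})$ bits of communication and $\Ot(dL)$ rounds.
\end{result}
\end{mdframed}

The protocol of~\cite{AKZ19}, which builds on Clarkson's algorithm~\cite{Clarkson95}, uses $d^4\polylog(n)$ bits when $L=O(\log n)$. Vempala, Wang and Woodruff~\cite{VWW20} asked for the communication complexity of linear programming. They obtained $\Ot(d^3L)$ bits from the center of gravity method, and a lower bound of $\Omega(d^2L)$ from linear systems. Braverman, Kol, Moran and Saxena~\cite{BKMS21} decide feasibility with $O(d^2\log d\log|U|)$ bits when the constraints come from a known set $U$. For $L$-bit constraints this is again $\Ot(d^3L)$. Ghadiri et al.~\cite{GLPSWY24} reach $\Ot(d^2L)$ bits, but only for approximate solutions of well-conditioned programs.

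To our knowledge, Result~\ref{res:upper} is the first polynomial improvement on $d^3L$ for exact linear programming. It saves a factor of about $\sqrt{d/L}$. In the setting $L=O(\log n)$ of~\cite{AKZ19}, its cost is $d^{5/2}\polylog(dn)$.

The number of rounds is also smaller than before when $n$ is unrestricted. Clarkson's algorithm takes $O(d\log n)$ iterations, which can be $d^2L$, and the center of gravity method takes $\Ot(d^2L)$. The interior point method of Lee and Sidford~\cite{LS14} takes $\Ot(d^{3/2}L)$ iterations to reach the accuracy $2^{-\Ot(dL)}$ that an exact solution requires. Our second result shows that $\Ot(dL)$ is the right answer.

\begin{mdframed}
\begin{result}\label{res:lower}
Any randomized two-party protocol for linear programming with $\poly(d,L)$ bits of communication needs $\Omega(dL/\log(dL))$ rounds.
\end{result}
\end{mdframed}

Result~\ref{res:lower} is a short adaptation of the planar lower bound of~\cite{AKZ19}. Our main contribution is Result~\ref{res:upper}. It does not close the gap to the $\Omega(d^2L)$ lower bound on bits. It is also specific to two sites, and its local computation takes exponential time.

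\paragraph{Techniques.} Although there are $2^{\Theta(d^2L)}$ possible optimal points, any single polytope with $L$-bit normals has only $2^{\Ot(dL)}$ vertices~\cite{ELS06}. Each player can therefore cover the possible primal-dual solutions by a \emph{private} list of $2^{\Ot(dL)}$ small cells. If the cells were points, then for each pair of candidates, one from each list, the sign of a bilinear form would rule out one of the two unless the form vanished. This resembles Yannakakis's protocol for clique versus independent set~\cite{Yannakakis91}, and a few sketch vectors would remove a constant fraction of one list.

Two difficulties remain. The first is that cells are not points, and subdividing them finely enough would bring back all $d^2L$ bits. We shrink them with linear tests instead. Roughly speaking, a useful test increases the number of known digits in some direction by a constant \emph{factor}, so a cell can undergo only $\Ot(d)$ useful tests. The second difficulty is that the vectors need up to $dL$ digits per coordinate. We write them in a basis made from actual constraints and replace this basis every $\Ot(\sqrt{dL})$ rounds. Then $\Ot(\sqrt{dL})$ digits suffice.

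\paragraph{Further Related Work.} Tsitsiklis and Luo~\cite{TL87} initiated the study of two-party convex optimization. Daum\'e et al.~\cite{DPSV12} and Kane et al.~\cite{KLMY19} studied distributed linear classification. The latter paper also proves a planar lower bound by round elimination. Cheaper protocols are known for structured programs such as bipartite matching~\cite{BBEMN22} and minimum cost flow~\cite{GJ25}. Among our tools, the skew-symmetric form of the optimality conditions comes from self-dual embeddings~\cite{YTM94}, Cauchy sketches are due to Indyk~\cite{Indyk06}, and our bases are barycentric spanners in the sense of~\cite{AK08}.

\section{Preliminaries}

\paragraph{Notations.} We assume $d\ge2$ and $L\ge1$. Logarithms are in base two, and
\[
\Lambda:=d\,(L+1+\lceil\log d\rceil),\qquad\text{so that}\qquad d!\,2^{(L+1)d}\le 2^\Lambda .
\]
We write $\norm\cdot$ for the Euclidean norm, $\fro\cdot$ for the Frobenius norm, and $\preceq$ for the positive semidefinite order. We often use that $\fro{UMV}$ is monotone in $U\T U$ and in $VV\T$.

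The vector $a$ is the \emph{normal} of the constraint $a\cdot x\ge b$, and we put $\bar a:=(a,-b)$. The following consequences of Cramer's rule are standard~\cite{Schrijver86}.

\begin{fact}\label{fact:cramer}
Consider integer constraints whose normals have entries of absolute value at most $2^L$. The coordinates of any vertex have a common denominator of at most $2^\Lambda$. Hence the slack of a constraint at a vertex is either $0$ or at least $2^{-\Lambda}$. If the right-hand sides are also at most $2^L$ in absolute value, every linear objective that attains its minimum does so in $[-2^\Lambda,2^\Lambda]^d$.
\end{fact}

\subsection{Polytopes with Small Normals}

A \emph{basis} of a polytope is a set of $d$ of its constraints that have independent normals and are tight at a common vertex. The first part of the next lemma is the volume argument of Elbassioni, Lotker and Seidel~\cite{ELS06}.

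\begin{lemma}\label{lem:few}
Let $P\subset\IR^d$ be a nonempty polytope defined by constraints with nonzero normals in $\mathbb Z^d\cap[-2^L,2^L]^d$.
\begin{enumerate}[label=(\roman*)]
\item There is a family $\cB$ of at most $2^\Lambda$ bases of $P$ such that every vector of $\IR^d$ is a nonnegative combination of the normals in one member of $\cB$.
\item There is a family $\cV$ of at most $2^{2\Lambda}$ tuples of $d+1$ vertices of $P$, with repetitions allowed, whose convex hulls cover $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Relax the $j$-th constraint by $\delta^j$. For all sufficiently small $\delta>0$, this gives a $d$-dimensional polytope $P_\delta\supseteq P$ with exactly $d$ tight constraints at each vertex, and these sets of constraints do not depend on $\delta$. Let $\cB$ be the family of these sets. Letting $\delta\to0$ shows that each is a basis of $P$.

The cones spanned by the normals of the members of $\cB$ form the normal fan of $P_\delta$. They cover $\IR^d$ and have disjoint interiors. For each member, the simplex spanned by the origin and its $d$ normals has volume at least $1/d!$ and lies in $[-2^L,2^L]^d$. Thus $|\cB|\le d!\,2^{(L+1)d}\le2^\Lambda$.

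For (ii), triangulate $P_\delta$ by joining one vertex to recursive triangulations of the facets that miss it. By induction on the dimension, the number of simplices is at most the number of maximal chains of faces. Since $P_\delta$ is simple, that number is $d!\,|\cB|\le2^{2\Lambda}$. The triangulation can be chosen independently of $\delta$, and by compactness the limits of its simplices cover $P$.
\end{proof}

\subsection{Cauchy Sketches}

A \emph{Cauchy vector} $\gamma$ is a standard Gaussian vector divided by the absolute value of an independent standard Gaussian. For fixed $p$, the variable $p\cdot\gamma$ is Cauchy with scale $\norm p$. Scales add under independent sums. A Cauchy variable $C$ of scale $1$ satisfies $\Pr(|C|>x)\le1/x$ and $\Pr(|C|<x)\le x$.

\begin{proposition}[cf.~\cite{Indyk06}]\label{prop:cauchy}
Let $N_1,N_2,\dots$ be finitely many matrices with $m$ rows. Let $\mu:=\sum_i\fro{N_i}$ and $g:=\sum_iN_i\gamma_i$, where the $\gamma_i$ are independent Cauchy vectors. Let $R\ge2$.
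\begin{enumerate}[label=(\roman*)]
\item With probability at least $1-2m^2/R$, we have $\mu/R\le\norm g\le R\mu$.
\item If $m=1$, then for a suitable $q=O(\log R)$, the median of $q$ independent copies of $|g|$ lies in $[0.95\mu,1.05\mu]$ with probability at least $1-1/R$.
\end{enumerate}
\end{proposition}
\begin{proof}
Each coordinate of $g$ is Cauchy with scale at most $\mu$, and some coordinate has scale at least $\mu/m$. The two tail bounds give (i). Part (ii) follows from the Chernoff bound, since $|C|$ has median $1$ and positive density there.
\end{proof}

\section{Algorithms}\label{sec:algo}

In this section we prove Result~\ref{res:upper}. We first turn each input into a list of cells and describe the protocol. We then show that the protocol keeps the correct cells, and finally bound its number of iterations.

\paragraph{Parameters.} Let $R:=\Lambda^{C_0}$ for a large absolute constant $C_0$, and set
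\[
m:=2d+2,\quad \lambda:=\lceil\sqrt\Lambda\rceil,\quad \theta:=2^{-\lambda}R^{-10},\quad
t_0:=R^{20},\quad t_{j+1}:=t_j^2,\quad \eta:=1/t_0 .
\]
Let $J=O(\log\Lambda)$ be the least integer with $t_J\ge\theta^{-2}$, and let $q$ be as in Proposition~\ref{prop:cauchy}. The protocol will send $N_{\rm vec}\le\Lambda^{3/2}\poly(C_0,\log\Lambda)$ vectors, where $N_{\rm vec}\ge J\ge 1$. We can therefore fix $C_0$ so that
\begin{equation}\label{eq:R}
R\ge100\,\Lambda\,m^2N_{\rm vec}.
\end{equation}

\subsection{From Linear Programs to Cells}\label{sec:cells}

Constraints with zero normal can be checked locally and discarded. Call an instance \emph{boxed} if it is feasible and each player holds the extra constraints $-2^\Lambda\le x_i\le2^\Lambda$. By Fact~\ref{fact:cramer}, a general instance reduces to at most three boxed ones.
\begin{enumerate}
\item To test feasibility, minimize a new variable $s\ge0$ subject to the constraints $a\cdot x+s\ge b$.
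\item If the instance is feasible, test boundedness by minimizing $c\cdot x$ subject to the constraints $a\cdot x\ge0$.
\item If it is also bounded, add the box to the original instance.
\end{enumerate}
From now on the instance is boxed. Let $P_A,P_B$ be the players' polytopes, and let $\cB_A,\cV_A,\cB_B,\cV_B$ be the families from Lemma~\ref{lem:few}. Every constraint takes $O(\Lambda)$ bits to write down.

Alice draws $\pi$ uniformly from $\{1,\dots,2^{5\Lambda}\}^d$ and sends it to Bob. Both set $\tilde c:=2^{10\Lambda}c+\pi$.

\begin{lemma}\label{lem:generic}
With probability at least $1-2^{-\Lambda}$, there are a vertex $x^*$ of $P_A\cap P_B$ minimizing $c\cdot x$, a subset $S_A$ of a member of $\cB_A$, and a subset $S_B$ of a member of $\cB_B$, with the following properties. The two subsets together consist of $d$ constraints with independent normals, all tight at $x^*$, and
\[
\tilde c=\sum_{a\in S_A}y_a\,a+\sum_{a\in S_B}y_a\,a\qquad\text{with}\qquad 2^{-\Lambda}\le y_a\le2^{13\Lambda}.
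\]
\end{lemma}
\begin{proof}
There are at most $(2^\Lambda2^d)^2\le2^{4\Lambda}$ pairs of such subsets. The vector $\tilde c$ lies in any fixed proper subspace with probability at most $2^{-5\Lambda}$. So with the stated probability it lies in no proper subspace spanned by the normals of a pair. Assume this is the case.

Let $x^*$ be a vertex minimizing $\tilde c\cdot x$. Distinct values of $c\cdot x$ at vertices differ by at least $2^{-2\Lambda}$, and $\pi\cdot x$ varies by at most $2^{7\Lambda}$ over the box. Hence $x^*$ also minimizes $c\cdot x$.

By duality, $\tilde c=c_A+c_B$, where $x^*$ minimizes $c_A\cdot x$ over $P_A$ and $c_B\cdot x$ over $P_B$. Write $c_A=\sum y'_a\,a$ with $y'\ge0$ over a member of $\cB_A$, and let $p\in P_A$ be the vertex of that member. Then
\[
\sum y'_a\,(a\cdot x^*-b)=c_A\cdot(x^*-p)\le0,
\]
so every constraint with $y'_a>0$ is tight at $x^*$. Do the same for $c_B$.

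By Carath\'eodory's theorem, $\tilde c$ is a positive combination of an independent subset of these tight normals. By our assumption this subset has size $d$. Cramer's rule and $\norm{\tilde c}_\infty\le2^{11\Lambda}$ give the bounds on $y_a$.
\end{proof}

We condition on the event of Lemma~\ref{lem:generic}.

\paragraph{A skew-symmetric form.} Write vectors of $\IR^m$ as pairs $(z,h)$, where $z=(x,x_0)\in\IR^{d+1}$ is the \emph{primal part} and $h\in\IR^{d+1}$ is the \emph{dual part}. Let $K_A$ be the cone of pairs such that $\bar a\cdot z\ge0$ for all of Alice's constraints and $h$ is a nonnegative combination of her vectors $\bar a$. Define $K_B$ in the same way. Both players know the skew-symmetric form
\[
\omega\big((z,h),(z',h')\big):=h'\cdot z-h\cdot z'+x_0\,(\tilde c\cdot x')-x_0'\,(\tilde c\cdot x),
\]
whose matrix we denote by $Q$, so that $\omega(u,v)=u\T Qv$.

Let $z^*:=(x^*,1)$, $h_A^*:=\sum_{S_A}y_a\bar a$ and $h_B^*:=\sum_{S_B}y_a\bar a$. Put $u^*:=(z^*,h_A^*)$ and $v^*:=(z^*,h_B^*)$. Tightness gives $h_A^*+h_B^*=(\tilde c,-\tilde c\cdot x^*)$, and therefore
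\begin{equation}\label{eq:sign}
\begin{aligned}
\omega\big(u^*,(z,h)\big)&=h\cdot z^*+h_B^*\cdot z\ \ge0&&\text{for all }(z,h)\in K_B,\\
\omega\big(v^*,(z,h)\big)&=h\cdot z^*+h_A^*\cdot z\ \ge0&&\text{for all }(z,h)\in K_A.
\end{aligned}
\end{equation}
The players now have symmetric roles. Every definition and statement below also applies with the roles exchanged.

\paragraph{Cells.} A \emph{cell} $X$ of Alice is given by an $m\times m$ matrix $T_X$ with the following columns:
\begin{itemize}
\item $d+1$ \emph{primal columns} $\mu_i\,((p_i,1),0)$, where $(p_0,\dots,p_d)\in\cV_A$ and each $\mu_i$ is either zero or an integer power of $1+\eta$ in $[2^{-4d\Lambda-1},1]$;
\item $d$ \emph{dual columns} $\mu_i'\,(0,\bar a_i)$, where the constraints $a_1,\dots,a_d$ form a member of $\cB_A$ and each $\mu'_i$ is either zero or an integer power of $1+\eta$ in $[2^{-\Lambda-1},2^{13\Lambda}]$;
\item one zero column.
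\end{itemize}
All columns lie in $K_A$. The number of cells is at most a public bound $N=2^{3\Lambda}\cdot O(d\Lambda/\eta)^m=2^{\Ot(\Lambda)}$. We use $X$ for Alice's cells and $Y$ for Bob's.

\begin{lemma}\label{lem:true}
There are a cell $X^*$ and a vector $\xi^*\in[1,1+\eta]^m$ with $u^*=T_{X^*}\xi^*$.
\end{lemma}
\begin{proof}
The point $x^*$ is a positive convex combination of affinely independent vertices from one tuple in $\cV_A$. Multiplying $z^*$ and each $(p_i,1)$ by its denominator gives integer vectors with entries at most $2^{2\Lambda}$. By Cramer's rule, every coefficient of the combination is at least
\[
\big(2^\Lambda\,(d+1)!\,2^{2\Lambda(d+1)}\big)^{-1}\ge2^{-4d\Lambda}.
\]
Round these coefficients, and the $y_a$ with $a\in S_A$, down to powers of $1+\eta$. Give the other columns coefficient zero and set $\xi_i^*=1$ for them.
\end{proof}

We call $X^*$ Alice's \emph{true cell}. She does not know which cell it is. We write
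\[
g_X(v):=T_X\T Qv\qquad\text{and}\qquad M_{XY}:=T_X\T QT_Y .
\]
Thus $\omega(T_X\xi,v)=\xi\cdot g_X(v)$ and $M_{YX}=-M_{XY}\T$.

\subsection{The Protocol}

\paragraph{The state of a cell.} Each cell $X$ carries a positive definite matrix $H_X$, which records what has been learned about the position of the solution within it. Initially $H_X=\Pi+\eta^{-2}(I-\Pi)$, where $\Pi$ is the orthogonal projection onto the all-ones direction. The protocol only adds positive semidefinite matrices to $H_X$.

A vector $\xi\in[1,1+\eta]^m$ is \emph{admissible} for $X$ if $\xi\T H_X\xi\le R^2$. Initially every such vector has $\xi\T H_X\xi\le3m$. A cell is deleted as soon as it has no admissible vector, and the protocol has one further deletion rule. All sums over cells range over the \emph{live} ones, meaning those not yet deleted.

Define
\[
W_X:=H_X^{-1/2},\qquad W_X[t]:=(H_X/t^2+I)^{-1/2},\qquad
w_X:=\prod_{j=1}^J\det\big(I+t_j^2H_X^{-1}\big)^{4/\log t_j}.
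\]
The matrix $W_X$ describes the current shape of the cell. The matrix $W_X[t]$ describes this shape enlarged by a factor $t$, with each axis capped at length one. We have $W_X^2\preceq I$, $W_X[t]^2\preceq I$ and $W_X[t]^2\preceq t^2W_X^2$. Since $1+t_j^2\le t_j^3$, the \emph{weight} $w_X$ satisfies
\begin{equation}\label{eq:weight}
1\le w_X\le2^{12mJ}.
\end{equation}
None of $W_X^2$, $W_X[t]^2$ and $w_X$ ever increases.

Let $\sigma_X$ be a top eigenvector of $W_X$, scaled so that its length is the top eigenvalue. Put $W_X^\perp:=W_X-\sigma_X\sigma_X\T/\norm{\sigma_X}$. Then $W_X^2=\sigma_X\sigma_X\T+(W_X^\perp)^2$. We use $T_X\sigma_X$ as the representative point of the cell.

\begin{lemma}\label{lem:axis}
For a live cell $X$, the sign of $\sigma_X$ can be chosen so that all its entries lie in $[1/(2R),1]$. With this choice, every admissible $\xi$ equals $\alpha\sigma_X+W_X^\perp\zeta$ for some $\alpha\ge1/2$ and $\norm\zeta\le R$. Moreover, $(W_X^\perp)^2\preceq2\eta^2\,W_X[t_0]^2$.
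\end{lemma}
\begin{proof}
All eigenvalues of $W_X$ except the top one are at most $\eta$, because this holds initially. For an admissible $\xi$, write $\xi=W_X\zeta$ with $\norm\zeta\le R$. Then $\xi=\alpha\sigma_X+W_X^\perp\zeta$ with $|\alpha|\le R$ and $\norm{W_X^\perp\zeta}\le\eta R\le1/2$. So every entry of $\alpha\sigma_X$ is at least $1/2$. Together with $\norm{\sigma_X}\le1$, this gives the first two statements. For the last, an eigenvalue $\mu\le\eta^2$ of $W_X^2$ corresponds to the eigenvalue $t_0^2\mu/(1+t_0^2\mu)\ge t_0^2\mu/2$ of $W_X[t_0]^2$.
\end{proof}

Let $\bar v:=\sum_Yw_YT_Y\mathbf 1$ be the weighted sum of all of Bob's live columns, and let
\[
\Gamma:=\omega(u^*,\bar v).
\]
By~\eqref{eq:sign}, each column contributes a nonnegative amount to $\Gamma$, so $\Gamma$ never increases. The aim of the protocol is to make $\Gamma$ tiny.

Alice cannot compute $\Gamma$. Instead each cell $X$ carries a number $\tau_X>0$, which is meant to bound $\Gamma$ if $X$ is the true cell. Initially all $\tau_X$ equal a public upper bound on $\Gamma$. Since $\omega(u^*,v)\le2^{O(\Lambda)}$ for each column $v$, we can take this bound to be $2^{O(\Lambda)}\cdot mN2^{12mJ}=2^{\Ot(\Lambda)}$.

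\paragraph{Frames.} Bob expresses his messages in the coordinates given by the next lemma. We call the vectors $e_1,\dots,e_m$ his \emph{frame}.

\begin{lemma}\label{lem:frame}
At any time, Bob can find vectors $e_1,\dots,e_m\in\IR^m$, described together by $O(d\Lambda)$ bits, and linear functionals $f_1,\dots,f_m$, such that:
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} $v=\sum_if_i(v)\,e_i$ for every column $v$ of a live cell of Bob;
\item\label{F2} $\sum_Yw_Y\sum_{v\text{ a column of }T_Y}|f_i(v)|\le m$ for every $i$;
\item\label{F3} $|\omega(u^*,e_i)|\le\Gamma$ for every $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\bar v=(\bar z,\bar h)$. We use at most $d+1$ vectors for the primal part and at most $d+1$ for the dual part, and pad with zeros. By~\eqref{eq:sign}, property~\ref{F3} follows once $\bar v\pm e_i\in K_B$. In this proof $a$ ranges over Bob's constraints.

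\emph{Primal part.} Let $s_a:=\bar a\cdot\bar z\ge0$. The vectors $\bar a$ span $\IR^{d+1}$ because of the box. For $\delta>0$, choose $d+1$ of the vectors $\bar a/(s_a+\delta)$ with the largest absolute determinant. One choice $a_0,\dots,a_d$ occurs for arbitrarily small $\delta$. Let $z_0,\dots,z_d$ be the basis dual to $\bar a_0,\dots,\bar a_d$. By Cramer's rule and $\delta\to0$,
\[
s_{a_i}\,|\bar a\cdot z_i|\le s_a\qquad\text{for all $a$ and $i$.}
\]
Round $s_{a_i}$ down to a power of two $\hat s_i$, leaving zero unchanged. Set $e_i:=(\hat s_iz_i,0)$ and $f_i(z,h):=\bar a_i\cdot z/\hat s_i$, with $f_i:=0$ if $\hat s_i=0$.

The displayed inequality gives $\bar v\pm e_i\in K_B$. The values $\bar a_i\cdot z$ on the live primal columns are nonnegative, and their weighted sum is $s_{a_i}\le2\hat s_i$. In particular they all vanish if $\hat s_i=0$. This gives~\ref{F1} and~\ref{F2} for the primal part.

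\emph{Dual part.} Let $\beta_a$ be the total weighted coefficient of $\bar a$ in the live dual columns, so that $\bar h=\sum_a\beta_a\bar a$. Consider only constraints with $\beta_a>0$, and work in the span of their vectors $\bar a$. Let $\norm\cdot_\cZ$ be the norm whose unit ball is $\cZ:=\{\sum_a\delta_a\bar a:|\delta_a|\le\beta_a\}$.

Choose a basis from $\cZ$ with the largest absolute determinant, and let $\varphi_i$ be its coordinate functionals. Then $|\varphi_i|\le1$ on $\cZ$, which means that $\sum_a\beta_a|\varphi_i(\bar a)|\le1$. Also $\norm h_\cZ\le\sum_i|\varphi_i(h)|$. Hence
\[
\sum_a\beta_a\norm{\bar a}_\cZ\le d+1 .
\]
Now choose a basis with the largest absolute determinant among the vectors $\bar a/\norm{\bar a}_\cZ$, and round each of its scale factors $1/\norm{\bar a}_\cZ$ down to a power of two. Take the resulting vectors as the dual parts of the remaining $e_i$, with primal part zero, and let the $f_i$ be their coordinate functionals.

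These vectors lie in $\cZ$, so $\bar v\pm e_i\in K_B$. Property~\ref{F1} is immediate. Cramer's rule gives $|f_i(0,\bar a)|\le2\norm{\bar a}_\cZ$, and~\ref{F2} follows from the last display.

The frame is specified by at most $m$ constraints and $m$ scale factors. By Fact~\ref{fact:cramer}, \eqref{eq:weight} and the definition of cells, every nonzero factor lies between $2^{-O(d\Lambda)}$ and $2^{\Ot(\Lambda)}$. Its exponent therefore takes $O(\log\Lambda)$ bits.
\end{proof}

To \emph{transmit} a linear combination $v$ of his columns, Bob rounds each $f_i(v)$ to a multiple of $\theta$ and sends the results. Alice obtains a vector
\[
\tilde v=v+\sum_i\delta_ie_i\qquad\text{with}\qquad|\delta_i|\le\theta .
\]
Given a matrix $U_Y$ for each live cell $Y$, a \emph{sketch} of $(U_Y)$ is the vector $\sum_Yw_YT_YU_Y\gamma_Y$, where the $\gamma_Y$ are fresh independent Cauchy vectors. A vector $U_Y$ is treated as a matrix with one column.

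The protocol consists of \emph{epochs}. We describe an epoch with Bob sending and Alice updating. The same steps run simultaneously in the other direction. Within an iteration, all messages, and the quantities $W_X$, $W_X^\perp$ and $\sigma_X$, are computed from the state at the start of that iteration.

\begin{mdframed}
\textbf{Algorithm 1: One Epoch.}
\begin{enumerate}[leftmargin=*]
\item Bob sends a new frame. For each live $X$, Alice sets $\eps_X:=m\theta\tau_X$ and adds $\tau_X^{-2}\sum_ig_X(e_i)g_X(e_i)\T$ to $H_X$.
\item Repeat for $\ell:=1+\lceil8(2J+3)\ln(1/\theta)\rceil$ iterations:
\begin{enumerate}[label=(\alph*)]
\item Bob transmits the sum $v^\circ:=\sum_Yw_YT_Y\sigma_Y$, independent sketches $v^{(1)},\dots,v^{(q)}$ of $(\sigma_Y)$, and a sketch $v_j$ of $(W_Y[t_j])$ for each $0\le j<J$.
\item For each live $X$, Alice sets $\tau_X:=2R^2\big(\norm{W_Xg_X(\tilde v^\circ)}+\eps_X\big)$.
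\item She deletes $X$ if
\[
0.9\,\median_{i\le q}\big|\sigma_X\cdot g_X(\tilde v^{(i)})\big|-\sigma_X\cdot g_X(\tilde v^\circ)
\;>\;4R^2\norm{W_X^\perp g_X(\tilde v^{(1)})}+R^3\eps_X .
\]
\item Otherwise she adds $(R\tau_X)^{-2}\sum_{j<J}g_X(\tilde v_j)g_X(\tilde v_j)\T$ to $H_X$.
\end{enumerate}
\end{enumerate}
\end{mdframed}

Step~2(c) compares a sum of absolute values with the corresponding signed sum. It detects cells that violate~\eqref{eq:sign} against a substantial part of Bob's list. Step~2(d) shrinks the cells that are too wide for this test.

After Step~1 we have $\norm{W_Xg_X(e_i)}\le\tau_X$ for all $i$, where $\tau_X$ has its value from the start of the epoch. Consequently, throughout the epoch,
\begin{equation}\label{eq:round}
\norm{Ug_X(\tilde v)-Ug_X(v)}\le\eps_X\qquad\text{whenever }U\T U\preceq W_X^2 .
\end{equation}
We apply this with $U$ equal to $W_X$, $\sigma_X\T$, $W_X^\perp$ and $W_X[t]/t$.

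\subsection{Correctness}

For a live cell $X$, define
\[
n_X:=\sum_Yw_Y|\sigma_X\T M_{XY}\sigma_Y|,\qquad
s_X:=\sum_Yw_Y\,\sigma_X\T M_{XY}\sigma_Y,\qquad
\nu_X:=\sum_Yw_Y\norm{W_X^\perp M_{XY}\sigma_Y}.
\]
Note that $\sigma_X\cdot g_X(v^\circ)=s_X$. By Proposition~\ref{prop:cauchy}, for any fixed $X$ and iteration, with probability at least $1-3m^2/R$ we have
\begin{equation}\label{eq:accurate}
\median_i|\sigma_X\cdot g_X(v^{(i)})|\in[0.95\,n_X,\,1.05\,n_X]
\quad\text{and}\quad
\norm{W_X^\perp g_X(v^{(1)})}\in[\nu_X/R,\,R\nu_X].
\end{equation}

\begin{lemma}\label{lem:correct}
With probability at least $1-5m^2N_{\rm vec}/R$, the following holds at all times, together with its counterpart for Bob: the cell $X^*$ is live, $\xi^*$ is admissible for it, and $\tau_{X^*}\ge\Gamma$.
\end{lemma}
\begin{proof}
We argue by induction over the steps and write $X=X^*$. We show that each vector received adds at most $1$ to $(\xi^*)\T H_X\xi^*$. This keeps $\xi^*$ admissible, since $3m+N_{\rm vec}\le R^2$.

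In Step~1, property~\ref{F3} gives $|\xi^*\cdot g_X(e_i)|=|\omega(u^*,e_i)|\le\Gamma\le\tau_X$, as required.

In Step~2(b), Lemma~\ref{lem:axis}, \eqref{eq:sign}, the admissibility of $\xi^*$ and~\eqref{eq:round} give
\[
\Gamma\le2R\,\omega(u^*,v^\circ)=2R\,\xi^*\cdot g_X(v^\circ)\le2R^2\norm{W_Xg_X(v^\circ)}\le\tau_X .
\]

For Step~2(c), write $\xi^*=\alpha\sigma_X+W_X^\perp\zeta$ as in Lemma~\ref{lem:axis}. Since $T_Y\sigma_Y\in K_B$, we have $(\xi^*)\T M_{XY}\sigma_Y\ge0$. It follows that
\[
\sigma_X\T M_{XY}\sigma_Y\ge-2R\norm{W_X^\perp M_{XY}\sigma_Y}
\]
for every $Y$, and so $n_X-s_X\le4R\nu_X$. If~\eqref{eq:accurate} holds, the left side of the test is at most
\[
n_X-s_X+2\eps_X\le4R\nu_X+2\eps_X\le4R^2\norm{W_X^\perp g_X(\tilde v^{(1)})}+(4R^2+2)\eps_X ,
\]
and $X$ is not deleted.

In Step~2(d), the variable $\omega(u^*,v_j)$ is Cauchy. Since $W_Y[t_j]^2\preceq I$, its scale is at most $\sum_Yw_Y\norm{T_Y\T Q\T u^*}_1$, which equals $\Gamma$ by~\eqref{eq:sign}. So $|\omega(u^*,v_j)|\le R\tau_X/2$ with probability at least $1-2/R$. Rounding changes this value by at most $R\eps_X\le\tau_X$. Hence $|\xi^*\cdot g_X(\tilde v_j)|\le R\tau_X$, as required.

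A union bound over both directions and all iterations completes the proof.
\end{proof}

\subsection{Progress in an Epoch}

We say that the state is \emph{$F$-bounded} if $\sum_Xw_X\tau_X\le F$ and $\sum_Yw_Y\tau_Y\le F$.

\begin{lemma}\label{lem:epoch}
If an epoch starts in an $F$-bounded state, then with probability at least $1-1/R$ it ends in a $2^{-\lambda}F$-bounded state.
\end{lemma}

To prove the lemma, we measure the total size of $\omega$ between the two lists. Let
\[
\rho_X:=\sum_Yw_Y\fro{W_XM_{XY}W_Y},\qquad Z:=\sum_Xw_X\rho_X .
\]
We also need versions in which the cells of one player are enlarged:
\[
Z_A(t):=\sum_{X,Y}w_Xw_Y\fro{W_X[t]M_{XY}W_Y},\qquad
Z_B(t):=\sum_{X,Y}w_Xw_Y\fro{W_XM_{XY}W_Y[t]}.
\]
Our potential is the following sum of $2J+3$ terms, none of which ever increases:
\[
\Phi:=Z+\sum_{j=0}^Jt_j^{-1/2}Z_A(t_j)+\sum_{j=0}^Jt_j^{-1/2}Z_B(t_j).
\]

\begin{claim}\label{clm:start}
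After Step~1, $\Phi\le RF$. If $\Phi>R^7\theta F$ at the start of an iteration, then the largest term $D$ of $\Phi$ is not one of the two with $j=J$. In that case both $\sum_Xw_X\eps_X$ and $\sum_Yw_Y\eps_Y$ are at most $R^{-5}D$.
\end{claim}
\begin{proof}
Let $\tau_X$ have its value from the start of the epoch. After Step~1, properties~\ref{F1} and~\ref{F2} give
\[
\sum_Yw_Y\fro{W_XM_{XY}}\le\sum_Yw_Y\sum_{v\text{ a column of }T_Y}\ \sum_i|f_i(v)|\,\norm{W_Xg_X(e_i)}\le m^2\tau_X .
\]
So $Z$ and all $Z_B(t)$ are at most $m^2F$, and by symmetry so are all $Z_A(t)$. Thus $\Phi\le(2J+3)m^2F\le RF$.

The terms with $j=J$ are at most $\theta m^2F$, and $\sum_Xw_X\eps_X\le\theta mF$. If $\Phi>R^7\theta F$, then $D\ge\Phi/(2J+3)\ge R^6\,\theta m^2F$, and the remaining statements follow.
\end{proof}

The next two claims concern an iteration that starts with $\Phi>R^7\theta F$. In the first, the cells behave like points and the deletion test makes progress.

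\begin{claim}\label{clm:delete}
If the largest term is $D=Z$, then the iteration decreases it by at least $D/8$ in expectation.
\end{claim}
\begin{proof}
We have $Z_A(t_0)\le t_0^{1/2}Z$, so Lemma~\ref{lem:axis} gives
\[
\sum_Xw_X\nu_X\le\sum_{X,Y}w_Xw_Y\fro{W_X^\perp M_{XY}W_Y}\le\sqrt2\,\eta\,Z_A(t_0)\le2R^{-10}Z .
\]
The same holds with the players exchanged. By the triangle inequality,
\[
\fro{W_XM_{XY}W_Y}\le|\sigma_X\T M_{XY}\sigma_Y|+\fro{W_X^\perp M_{XY}W_Y}+\fro{W_XM_{XY}W_Y^\perp}.
\]
Summing over all pairs gives $\sum_Xw_Xn_X\ge0.9Z$.

Skew-symmetry gives $\sum_Xw_Xs_X=-\sum_Yw_Ys_Y$. Exchanging the players if necessary, assume that $\sum_Xw_Xs_X\le0$. Since $s_X\ge-n_X$, the cells with $s_X\le n_X/2$ contribute at least a third of $\sum_Xw_Xn_X$, and hence at least $0.3Z$. The cells with $n_X<R^4(\nu_X+\eps_X)$ contribute at most $R^4(2R^{-10}+R^{-5})Z\le0.05Z$. So the cells with
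\[
s_X\le n_X/2\qquad\text{and}\qquad n_X\ge R^4(\nu_X+\eps_X)
\]
contribute at least $Z/4$.

Fix such a cell and suppose that~\eqref{eq:accurate} holds, which has probability at least $1/2$. The left side of the test in Step~2(c) is at least $0.35\,n_X-2\eps_X$. The right side is at most $5R^3(\nu_X+\eps_X)\le5n_X/R$. Since $n_X\ge R^4\eps_X>0$, the cell is deleted. This removes $w_X\rho_X\ge w_Xn_X$ from $Z$.
\end{proof}

In the remaining case, one of the enlarged sketches is much larger than the current bounds $\tau_X$. It then shrinks many cells enough to halve their weights.

\begin{claim}\label{clm:shrink}
If the largest term is $D=t_j^{-1/2}Z_B(t_j)$ or $D=t_j^{-1/2}Z_A(t_j)$ with $j<J$, then the iteration decreases it by at least $D/8$ in expectation.
\end{claim}
\begin{proof}
By symmetry we consider $Z_B$. Put $s:=t_j$ and $t:=t_{j+1}=s^2$. Define
\[
r_X:=\sum_Yw_Y\fro{W_XM_{XY}W_Y[s]},\qquad
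\kappa_X:=\sum_Yw_Y\fro{W_X[t]M_{XY}W_Y},
\]
and let $b_X:=\rho_X+2\eps_X+\kappa_X/s$.

We have $\sum_Xw_Xr_X=Z_B(s)=s^{1/2}D$. Since $D$ is the largest term, $Z\le D$ and $Z_A(t)\le sD$. With Claim~\ref{clm:start}, this gives $\sum_Xw_Xb_X\le4D$. Hence the cells with
\begin{equation}\label{eq:good}
b_X\le8s^{-1/2}r_X
\end{equation}
contribute at least half of $Z_B(s)$. Since $r_X$ never increases, it suffices to show that each such cell is deleted or loses half its weight with probability at least $1/2$.

Fix such a cell and let $g:=g_X(\tilde v_j)$. Since $\norm{W_Xg_X(v^\circ)}\le\rho_X$, Step~2(b) sets
\begin{equation}\label{eq:tau}
\tau_X\le2R^2(\rho_X+2\eps_X),
\end{equation}
which is at most $2R^2b_X$. Apply Proposition~\ref{prop:cauchy}(i) twice, together with~\eqref{eq:round} and $W_Y[s]^2\preceq s^2W_Y^2$. With probability at least $1/2$, we get both
\[
\norm{W_Xg}\ge\frac{r_X}R-\eps_X\ge\frac{r_X}{2R}
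\qquad\text{and}\qquad
\frac{\norm{W_X[t]g}}t\le\frac{Rs\kappa_X}t+\eps_X\le Rb_X .
\]

Now $\det(I+t^2H_X^{-1})=\det(H_X+t^2I)/\det H_X$ and $(H_X+t^2I)^{-1}=W_X[t]^2/t^2$. By the matrix determinant lemma, adding $gg\T/(R\tau_X)^2$ to $H_X$ multiplies this ratio of determinants by
\[
\frac{R^2\tau_X^2+\norm{W_X[t]g}^2/t^2}{R^2\tau_X^2+\norm{W_Xg}^2}
\le\frac{5R^6b_X^2}{r_X^2/(4R^2)}
\le\frac{1280R^8}{s}\le s^{-1/2}=t^{-1/4}.
\]
Here we used~\eqref{eq:good} and $s\ge R^{20}$. The factor of $w_X$ with index $j+1$ is therefore multiplied by at most $(t^{-1/4})^{4/\log t}=1/2$. The other factors do not increase, and the other additions to $H_X$ can only lower $w_X$ further.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:epoch}]
Let $\Phi'$ equal $\Phi$ when $\Phi>R^7\theta F$, and zero otherwise. By the three claims, $\Phi'\le RF$ after Step~1, and each iteration multiplies its expectation by at most $1-\frac1{8(2J+3)}$. After $\ell-1$ iterations its expectation is at most $\theta RF$. By Markov's inequality, $\Phi\le R^7\theta F$ at that time with probability at least $1-1/R$.

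Inequality~\eqref{eq:tau} holds for every cell. So the last iteration produces
\[
\sum_Xw_X\tau_X\le2R^2\big(R^7\theta F+2m\theta F\big)\le R^{10}\theta F=2^{-\lambda}F,
\]
and likewise for Bob.
\end{proof}

\subsection{Recovering the Solution}

\begin{theorem}\label{thm:main}
There is a randomized two-party protocol that solves every linear program with $d$ variables and $L$-bit coefficients with probability at least $1-1/\Lambda$. It uses $\Ot(d\Lambda^{3/2})=\Ot(d^{5/2}L^{3/2})$ bits and $\Ot(dL)$ rounds.
\end{theorem}
\begin{proof}
Consider a boxed instance. By~\eqref{eq:weight}, the initial state is $F_0$-bounded for a public $F_0=2^{\Ot(\Lambda)}$. The players run $\lceil(\log F_0+3\Lambda)/\lambda\rceil=\Ot(\sqrt\Lambda)$ epochs. Suppose that the events of Lemmas~\ref{lem:generic}, \ref{lem:correct} and~\ref{lem:epoch} all hold. Since $w_{X^*}\ge1$, at the end we have
\[
\Gamma\le\tau_{X^*}\le2^{-3\Lambda}.
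\]

Let $\mu'(0,\bar a)$ be a nonzero dual column of a live cell of Bob. By~\eqref{eq:sign} and~\eqref{eq:weight}, $\mu'\,\bar a\cdot z^*\le\Gamma$. Since $\mu'\ge2^{-\Lambda-1}$, the slack of this constraint at $x^*$ is less than $2^{-\Lambda}$. By Fact~\ref{fact:cramer} it is zero. So all constraints that occur in Bob's nonzero live dual columns are tight at $x^*$. They include $S_B$, because his true cell is live. The same holds for Alice and $S_A$.

Each player sends a maximal subset of these constraints with independent normals. Together these normals span $\IR^d$, so both players find $x^*$ by solving the corresponding equations.

It remains to count bits. By~\ref{F2}, and because weights only decrease during an epoch, $|f_i(v^\circ)|\le m$. For the same reason, $f_i(v)$ is Cauchy with scale at most $m$ for every sketch $v$. The players abort if a transmitted coefficient exceeds $R$ in absolute value, which happens with probability at most $m^2N_{\rm vec}/R$.

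A vector thus costs $O(m\log(R/\theta))=\Ot(d\lambda)$ bits. An epoch has $\ell=\Ot(\lambda)$ iterations, each with $O(\log\Lambda)$ vectors, so it costs $O(d\Lambda)+\Ot(d\lambda^2)=\Ot(d\Lambda)$ bits. Sending $\pi$ and the final constraints costs $O(d\Lambda)$ bits. The totals are $\Ot(d\Lambda^{3/2})$ bits and $\Ot(\Lambda)$ rounds.

By~\eqref{eq:R}, the failure probability is at most $2^{-\Lambda}+7m^2N_{\rm vec}/R\le1/(3\Lambda)$. A general instance needs at most three boxed ones, each with at most $d+1$ variables.
\end{proof}

\section{Examples and Applications}

In each problem below, $n$ data items with integer entries of absolute value at most $2^L$ are divided between two sites. All protocols succeed with probability $1-O(1/(dL))$.

\subsection{Linear Separability}

Given points $p_i\in\mathbb Z^d$ with labels $y_i\in\{-1,1\}$, the task is to find a hyperplane that strictly separates the two labels, or to report that none exists. This is the feasibility problem $y_i(x\cdot p_i-x_0)\ge1$ in $d+1$ variables. It contains proper learning of halfspaces. When each site holds one label, it is the convex set disjointness problem of~\cite{KLMY19,BKMS21} on a grid.

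\begin{corollary}
Linear separability can be solved with $\Ot(d^{5/2}L^{3/2})$ bits. In particular, proper learning of halfspaces and convex set disjointness over $\{0,1\}^d$ take $\Ot(d^{5/2})$ bits.
\end{corollary}

On the Boolean cube, the protocols of~\cite{VWW20,BKMS21} give $\Ot(d^3)$ bits.

\subsection{Regression}

Chebyshev regression minimizes $\max_i|a_i\cdot x-b_i|$, and is a linear program in $d+1$ variables.

Least absolute error regression minimizes $\sum_i|a_i\cdot x-b_i|$. Its usual formulation has one extra variable per item. Because Theorem~\ref{thm:main} allows any number of constraints, two extra variables are enough. Alice imposes $y_A\ge\sum_i\pm(a_i\cdot x-b_i)$ over her items, for every choice of signs. Bob does the same with $y_B$, and the objective is $y_A+y_B$. All coefficients are at most $n2^L$ in absolute value.

\begin{corollary}
Chebyshev regression can be solved exactly with $\Ot(d^{5/2}L^{3/2})$ bits. Least absolute error regression can be solved exactly within the same bound with $L$ replaced by $L+\lceil\log n\rceil$.
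\end{corollary}

For comparison, the bounds of~\cite{VWW20} for two sites are $\Ot(d^3L)$ bits for the first problem and $\Ot(\min\{d^2L/\eps^2,\,d^3L/\eps\})$ bits for a $(1+\eps)$-approximation of the second, up to factors polylogarithmic in $n/\eps$.

\section{Lower Bounds}

We now prove Result~\ref{res:lower}. The argument is the round elimination used for two-curve intersection in~\cite{AKZ19}; see also~\cite{KLMY19}. We state it in terms of slopes, which keeps all numbers integral. We then use the $d$ variables to simulate coefficients of $\Theta(dL)$ bits.

\subsection{Background}

For a two-party function $f$, let $f^{(k)}$ be the following problem. Alice holds $x_1,\dots,x_k$. Bob holds an index $i$, an input $y$, and $x_1,\dots,x_{i-1}$. They must compute $f(x_i,y)$. Protocols in this section use public coins, and the recipient of the last message gives the answer.

\begin{lemma}[Round elimination~\cite{SV08}]\label{lem:elim}
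Suppose that $f^{(k)}$ has an $r$-round protocol with error less than $\delta$, in which Alice speaks first and every message has $B$ bits. Then $f$ has an $(r-1)$-round protocol with error less than $\delta+\sqrt{B/k}$, in which Bob speaks first and every message has $B$ bits.
\end{lemma}

\subsection{The Crossing Problem}

In $\Cross(n,H)$, Alice and Bob hold nondecreasing integer sequences $\alpha,\beta\in[-H,H]^n$. They must output the parity of $\chi(\alpha,\beta):=|\{i:\alpha_i+\beta_i<0\}|$. The problem is symmetric in the two players.

\begin{lemma}\label{lem:cross}
Let $k:=50r^2B$. Then $\Cross(2k^r,(4k)^r)$ has no $r$-round protocol with $B$-bit messages and error at most $1/3$.
\end{lemma}
\begin{proof}
For even $n$, the problem $\Cross(n,H)^{(k)}$ reduces to $\Cross(kn,4kH)$ without communication. Alice concatenates her $k$ sequences, adding $2Hj$ to the $j$-th. Bob puts $\beta-2Hi$ in block $i$, the value $-4kH$ in all earlier blocks, and $4kH$ in all later ones. Both new sequences are nondecreasing. The new value of $\chi$ exceeds the desired one by $(i-1)n$, which is even.

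Suppose that the protocol exists. Apply this reduction and Lemma~\ref{lem:elim} $r$ times, exchanging the players each time. We obtain a protocol for $\Cross(2,1)$ with no communication and error less than $0.34+1/\sqrt{50}<1/2$. But a player holding $(0,0)$ cannot tell whether the other holds $(0,0)$ or $(-1,0)$, and the two answers differ.
\end{proof}

\subsection{Lower Bound for Linear Programming}

\begin{theorem}\label{thm:lower}
Let $d\ge4$. If a two-party protocol solves linear programs with $d$ variables and $L$-bit coefficients with probability at least $2/3$, using $r$ rounds and $C\ge2$ bits, then $r=\Omega(dL/\log C)$.
\end{theorem}
\begin{proof}
We may assume $1\le r\le C$. Pad every message to $B:=2C$ bits, and take $k$, $n:=2k^r$ and $H:=(4k)^r$ as in Lemma~\ref{lem:cross}.

Given an instance of $\Cross(n,H)$, let $G_A$ and $G_B$ be the convex piecewise linear functions on $[0,n]$ that vanish at $0$ and have slopes $2\alpha_i+1$ and $2\beta_i$ on $[i-1,i]$. The slope of $G_A+G_B$ there is negative if $\alpha_i+\beta_i<0$ and positive otherwise. So $\chi(\alpha,\beta)$ is the unique optimal value of $x$ in the linear program
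\[
\min\ y_A+y_B\qquad\text{subject to}\qquad y_A\ge G_A(x),\quad y_B\ge G_B(x),\quad 0\le x\le n .
\]
Each player can write down his or her own constraints. The variables $y_A,y_B$ have coefficients $0$ or $1$, and all other coefficients are integers of absolute value at most $6nH$.

Let $p:=\lfloor(d-2)/2\rfloor$. Use variables $x_j,o_j$ for $0\le j<p$, where $x_0$ is $x$, and impose
\[
o_0=1,\qquad x_j=2^Lx_{j-1},\qquad o_j=2^Lo_{j-1}.
\]
If $6nH<2^{pL}$, we can expand every coefficient in base $2^L$. This gives an equivalent program with at most $d$ variables and $L$-bit coefficients, and the protocol would contradict Lemma~\ref{lem:cross}. Hence $12(4k^2)^r=6nH\ge2^{pL}$. Since $k\le100C^3$, the theorem follows.
\end{proof}

\end{document}
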